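\documentclass{amsart}
\usepackage{amssymb,latexsym,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddc}{dd^{c}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Twisted and complete Ricci-flat metrics]{Twisted and complete Ricci-flat metrics on Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study a compact K\"ahler manifold $M$ fibred over $\PP^1$ such that the complement $U$ of one fibre has trivial canonical bundle. We show that $U$ carries a complete Ricci-flat K\"ahler metric if and only if $H^0(M,K_M)=0$. In that case there is exactly one such metric for each K\"ahler class of $M$ and each volume constant. The dimension and the singular fibres are arbitrary, and the uniqueness requires no asymptotic condition. We also find the sharp threshold for the twisted equation, and show that the complete metrics are limits of twisted metrics on $M$.
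\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

Let $M$ be a compact K\"ahler manifold of dimension $n\geq2$, and let $f:M\to\PP^1$ be a surjective holomorphic map with connected fibres. Put $D=f^{-1}(\infty)$ and $U=M\setminus D$. We call $f:U\to\CC$ a \emph{Calabi--Yau fibration} if $K_U$ is holomorphically trivial. We write $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric(\omega)=-\ddc\log\omega^n$. Given a smooth semipositive $(1,1)$--form $\eta$ on $\PP^1$, we look for complete K\"ahler metrics on $U$ which solve the twisted equation
\begin{equation}\label{eq:main}
\Ric(\omega)=f^*\eta .
\end{equation}
The main case is $\eta=0$.

A conical metric along a divisor can be produced by solving twisted equations whose twisting forms concentrate on the divisor. Jin--Liu--Zhang \cite{JLZ} carried this out for K\"ahler--Ricci solitons on Fano manifolds, with positive cone angle. When the whole first Chern class is concentrated on the divisor, the cone angle is zero and one expects a complete Ricci-flat metric on the complement. The construction of such metrics is a problem of Yau \cite{YauICM} and Tian--Yau \cite{TY}. For a smooth anticanonical divisor in a Fano manifold it was solved in \cite{TY}, and Biquard--Guenancia \cite{BG} obtained the solution as a limit of conical metrics. For singular divisors in Fano manifolds, see Collins--Li \cite{CL} and Collins--Tong--Yau \cite{CTY}.

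When the divisor is a fibre, the following is known. The case of a smooth fibre, and its orbifold version, is treated in \cite{TY} and by Haskins--Hein--Nordstr\"om \cite{HHN}; see also Chen--Wei \cite{CW}. Hein \cite{Hein} allowed an arbitrary Kodaira fibre in a rational elliptic surface, using the semi-flat metrics of \cite{GSVY}. Recently Liang \cite{Liang} treated Lefschetz K3 fibrations over $\CC$, and pointed out the problem for general Calabi--Yau fibrations. These constructions start from an approximate solution at infinity. Such a model is not available when the fibres degenerate arbitrarily in higher dimension. In this paper, we solve the problem in general without a model.

Blowing up centres in $D$ does not change $U$, and a K\"ahler form on $M$ differs on $U$ from a K\"ahler form on the blow-up by $\ddc$ of a smooth function. So we always assume that $f^*(\infty)=\sum m_iD_i$ has simple normal crossing support. Let $w$ be the coordinate on $\CC$. The sheaf $f_*K_M$ is a line bundle on $\PP^1$. A generator over $\CC$ gives a meromorphic $n$--form $\Omega$ on $M$, and the holomorphic $n$--forms on $U$ are the products of $\Omega$ with entire functions of $w$. In particular $\Omega$ has no zeros on $U$.

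\begin{defn}
Let $e_i=1+\operatorname{ord}_{D_i}\Omega$. We define
\[
R(f)=\max_i\Big(-\frac{e_i}{m_i}\Big).
\]
We let $j+1$ be the largest number of components $D_i$ which attain this maximum and have a common point. Thus $0\leq j\leq n-1$.
\end{defn}

\begin{rem}\label{rem:pg}
We have $R(f)\geq0$ if and only if $\Omega$ has a pole along $D$. A holomorphic $n$--form on $M$ is a polynomial in $w$ times $\Omega$. Hence $R(f)\geq0$ if and only if $H^0(M,K_M)=0$.
\end{rem}

Let $b=\int_{\PP^1}\eta$. Write $\eta=\ddc h$ on $\CC$, where $h-b\log(1+|w|^2)$ is smooth on $\PP^1$. For a constant $c>0$ set
\begin{equation}\label{eq:mu}
\mu=c\,e^{-h}(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega,\qquad \delta=R(f)-b .
\end{equation}
A K\"ahler metric with $\omega^n=\mu$ solves \eqref{eq:main}. Our first theorem says that $R(f)$ is the exact threshold.

\begin{thm}\label{thm:1}
Let $f:U\to\CC$ be a Calabi--Yau fibration. The equation \eqref{eq:main} has a complete K\"ahler solution on $U$ if and only if $b\leq R(f)$. Furthermore, every complete solution satisfies $\omega^n=\mu$ for some $c>0$.
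\end{thm}

The second theorem is the analogue on $U$ of the Calabi conjecture. Completeness is the only condition imposed at infinity.

\begin{thm}\label{thm:2}
Assume that $b\leq R(f)$. For every K\"ahler form $\kappa$ on $M$ and every $c>0$, there is exactly one complete K\"ahler metric on $U$ of the form $\omega=\kappa+\ddc\psi$, with $\psi\in C^\infty(U)$, such that $\omega^n=\mu$.
\end{thm}

Taking $\eta=0$ and using Remark \ref{rem:pg}, we get the following corollary.

\begin{cor}\label{cor:1}
For a Calabi--Yau fibration, the following conditions are equivalent:
\begin{enumerate}
\item $U$ admits a complete Ricci-flat K\"ahler metric,
\item $\int_U(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega=+\infty$,
\item $H^0(M,K_M)=0$.
\end{enumerate}
They hold whenever $f^*(\infty)$ is an anticanonical divisor, whatever its singularities.
\end{cor}

\begin{rem}
\mbox{}
\begin{enumerate}
\item The corollary includes maximal degenerations at infinity, i.e. $j=n-1$. It applies to the proper Landau--Ginzburg models which occur as mirrors of Fano manifolds; see section \ref{sec:6}.
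\item The uniqueness results in \cite{Hein,HHN,CJL} concern metrics with prescribed behaviour at infinity. Theorem \ref{thm:2} removes that assumption.
\item Among noncompact base curves, $\CC$ is the essential case. If the total space has a complete K\"ahler metric with $\Ric\geq0$, Yau's Liouville theorem on its universal cover excludes a hyperbolic base. Over $\CC^*$ there are two ends, and the metric splits by the Cheeger--Gromoll theorem.
\item We treat only the K\"ahler classes which come from a compactification. We do not obtain the fine asymptotics which \cite{Hein,HHN} give in their cases.
\end{enumerate}
\end{rem}

The solution is constructed from twisted metrics on $M$. Assume $\delta\geq0$, and let $\theta=f^*\ddc\log(1+|w|^2)$. For small $\eps>0$, Yau's theorem gives $A_\eps>0$ and a current $\omega_\eps\in[\kappa+A_\eps\theta]$ with bounded potential, which is a K\"ahler metric on $U$ and satisfies
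\begin{equation}\label{eq:approx}
\omega_\eps^n=\rho_\eps\mu,\qquad \rho_\eps=(1+\eps^2|w|^2)^{-1-\delta}.
\end{equation}
On $U$ we then have
\begin{equation}\label{eq:ric}
\Ric(\omega_\eps)=f^*\eta+(1+\delta)\,\ddc\log(1+\eps^2|w|^2)\geq0 .
\end{equation}
If $\eta=0$ and $f^*(\infty)$ is reduced and anticanonical, then $\omega_\eps$ is smooth on $M$, and its Ricci form is the regularization of $[D]$ of the kind used in \cite{JLZ}.

\begin{thm}\label{thm:3}
As $\eps\to0$, the metrics $\omega_\eps$ converge in $C^\infty_{loc}(U)$ to the metric $\omega$ of Theorem \ref{thm:2}. Furthermore, for fixed $o\in U$ and large $r$, the volume of the ball $B_\omega(o,r)$ is comparable to $r^2$ if $\delta>0$, and to $r^{\frac{2j+2}{j+2}}$ if $\delta=0$.
\end{thm}

For $n=2$ and $\eta=0$ we recover the growth rates $1$, $\frac43$ and $2$ of \cite{Hein}.

The main observation is that the Monge--Amp\`ere energy of the potential along the fibres solves a \emph{linear} equation on the base. This bounds the maximum of the potential on each fibre from below. A Skoda type inequality and the Alexandrov--Bakelman--Pucci (ABP) method turn this into a pointwise estimate. For the uniqueness, we use that Aubin's $J$--functional along the fibres is subharmonic on the base.

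The paper is arranged as follows. In section \ref{sec:2}, we introduce the fibrewise functionals. In section \ref{sec:3}, we prove the Skoda type inequality. Section \ref{sec:4} contains the existence proof. In section \ref{sec:5}, we prove the uniqueness and the necessity of the condition $b\leq R(f)$. In the last section, we prove Theorem \ref{thm:3} and give some examples.

\section{Some fibrewise functionals}\label{sec:2}

We identify functions and forms on $\CC$ with their pull-backs to $U$. Let $F_w=f^{-1}(w)$, and let $\Sigma\subset\CC$ be the finite set of critical values. We fix a K\"ahler form $\kappa$ on $M$ and set
\[
V=\int_{F_w}\kappa^{n-1},\qquad \tau=1+\log(1+|w|^2),\qquad s=\log|w|^2,\qquad \gamma_0=ds\wedge d^cs .
\]
Then $\theta=\ddc\tau$, and $\gamma_0=\frac{\sqrt{-1}}{2\pi}|w|^{-2}dw\wedge d\bar w$ is a flat cylinder. We write $\Delta_\omega=\tr_\omega\ddc$. The notation $A\approx B$ means $C^{-1}B\leq A\leq CB$. Since $\tau\geq1$, multiplicative constants can be absorbed in $e^{C\tau}$.

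Let $\sigma_i$ be a defining section of $D_i$, with a smooth Hermitian norm, and put $x_i=-\log|\sigma_i|^2$. Cover $D$ by finitely many polydiscs $Q$, each relatively compact in a larger coordinate polydisc on which, after renumbering,
\begin{equation}\label{eq:chart}
1/w=z_1^{m_1}\cdots z_p^{m_p},\qquad D_l=\{z_l=0\}\quad(1\leq l\leq p).
\end{equation}
Here $|d(1/w)|_\kappa\geq |w|^{-1}/C$. Hence, for every neighbourhood $W$ of $\Sigma$,
\begin{equation}\label{eq:crude}
\mu\leq e^{C\tau}\kappa^n\ \text{ on }U,\qquad
\kappa^n\leq e^{C_W\tau}\kappa^{n-1}\wedge\theta\ \text{ on }U\setminus f^{-1}(W).
\end{equation}

The following estimate is standard; see Boucksom--Jonsson \cite{BJ} for a sharper form.

\begin{lem}\label{lem:fibre}
For large $|w|$, we have $f_*\mu\approx e^{\delta s}s^j\gamma_0$, and $f_*\kappa^n\leq Ce^{-as}\gamma_0$ for some $a>0$.
\end{lem}

\begin{proof}
In the chart \eqref{eq:chart}, put $y_l=-\log|z_l|^2$, so that $s=\sum m_ly_l$. Consider a volume form comparable to $\prod_{l\leq p}|z_l|^{2(c_l-1)}$ times Lebesgue measure. The density of its push-forward with respect to $\gamma_0$ is comparable to
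\[
\int_{\{\sum m_ly_l=s,\ y_l\geq-C\}}e^{-\sum c_ly_l}\,dy\approx e^{\delta's}s^{j'} .
\]
Here $\delta'=\max(-c_l/m_l)$, and $j'+1$ indices attain the maximum. For $\mu$ we have $c_l=e_l+bm_l$, and for $\kappa^n$ we have $c_l=1$. Now sum over the charts.
\end{proof}

Let $\omega_1$ be a K\"ahler form on $U$ with fibre volume $V$. Let $u\in C^\infty(U)$, and assume that $\omega_2=\omega_1+\ddc u$ is positive along the smooth fibres. For $w\notin\Sigma$ we define
\begin{align*}
E_{\omega_1}(u)(w)&=\frac1{nV}\sum_{k=0}^{n-1}\int_{F_w}u\,\omega_1^k\wedge\omega_2^{n-1-k},\\
J_{\omega_1}(u)(w)&=\frac1V\int_{F_w}u\,\omega_1^{n-1}-E_{\omega_1}(u)(w),\\
I_{\omega_1}(u)(w)&=\frac1V\int_{F_w}u\,(\omega_1^{n-1}-\omega_2^{n-1}).
\end{align*}
These are the energy and the Aubin--Yau functionals of $u|_{F_w}$. In particular
\[
E_{\omega_1}(u)\leq\sup_{F_w}u,\qquad 0\leq J_{\omega_1}(u)\leq I_{\omega_1}(u).
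\]
They are smooth off $\Sigma$ and locally bounded on $\CC$. The next lemma is the curvature formula for Deligne pairings (cf. \cite{PRS}).

\begin{lem}\label{lem:energy}
As currents on $\CC$,
\begin{align*}
\ddc E_{\omega_1}(u)&=\frac1{nV}f_*(\omega_2^n-\omega_1^n),\\
\ddc J_{\omega_1}(u)&=\frac1{nV}f_*\big(n(\omega_2-\omega_1)\wedge\omega_1^{n-1}-\omega_2^n+\omega_1^n\big).
\end{align*}
\end{lem}

\begin{proof}
The singular fibres have measure zero, so $E$ and $J$ are the push-forwards of smooth forms, regarded as currents. The proper push-forward commutes with $\ddc$, and $(\omega_2-\omega_1)\wedge\sum_k\omega_1^k\wedge\omega_2^{n-1-k}=\omega_2^n-\omega_1^n$.
\end{proof}

We also need the fibrewise average of the distance function.

\begin{lem}\label{lem:dist}
Let $\omega$ be a K\"ahler metric on $U$ with fibre volume $V$, and let $o\in U$. The function
\[
\bar d(w)=\frac1V\int_{F_w}d_\omega(o,\cdot)\,\omega^{n-1}
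\]
is $1$--Lipschitz on $\CC\setminus\Sigma$ for the metric $\chi_\omega=\frac1{nV}f_*\omega^n$.
\end{lem}

\begin{proof}
The orthogonal complements of the fibres form a connection. Its parallel transport preserves $\omega|_{F_w}$, because $\omega$ is closed. If $v^h$ is the horizontal lift of a tangent vector $v$, then $|v|^2_{\chi_\omega}=\frac1V\int_{F_w}|v^h|_\omega^2\,\omega^{n-1}$. By the Cauchy--Schwarz inequality, the average length of the horizontal lifts of a path is at most its $\chi_\omega$--length.
\end{proof}

\section{A Skoda type inequality}\label{sec:3}

The following proposition is a variant of Y. Li's uniform Skoda inequality \cite{Li}, from which we take the idea of chaining local estimates on logarithmic scales. We need a form with a fixed exponent, for K\"ahler families, so we give a proof. The truncation argument in it is classical (cf. \cite{BoGa}).

\begin{prop}\label{prop:skoda}
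Let $W$ be a neighbourhood of $\Sigma$. There are $\alpha>0$ and $C$ such that, for all $w\notin W$ and all smooth $\kappa$--plurisubharmonic functions $\varphi$ on $F_w$,
\begin{equation}\label{eq:skoda}
\int_{F_w}e^{-\alpha(\varphi-\sup\varphi)}\kappa^{n-1}\leq e^{C\tau(w)} .
\end{equation}
Consequently $\sup\varphi\leq\frac1V\int_{F_w}\varphi\,\kappa^{n-1}+C\tau(w)$, after enlarging $C$.
\end{prop}

\begin{proof}
First let $|w|$ be large. In each polydisc $Q$ use the coordinates
\[
(\log z_1,\dots,\log z_p,z_{p+1},\dots,z_n).
\]
Their Euclidean metric is uniformly equivalent to
\[
\varpi=\kappa+\sum_i dx_i\wedge d^cx_i,
\]
and $F_w$ is a union of affine hyperplanes. So every $q\in F_w$ is the centre of a Euclidean ball $B_q\subset F_w$ of fixed small radius. On $B_q$ the form $\kappa$ has a uniformly bounded potential, and $|x_i-x_i(q)|\leq C$.

Let $\ell(x)=\log(1+e^x)$, and put
\[
\kappa_q=K\kappa+\sum_i\ddc\,\ell\big(x_i-x_i(q)\big).
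\]
We have $0<\ell'<1$, $\ell''>0$ and $-C\kappa\leq\ddc x_i\leq C\kappa$ on $U$. Hence, for a fixed large $K$, we get $\kappa_q\geq\kappa$ on $F_w$ and $\kappa_q\geq\varpi/C$ on $B_q$. Also $\kappa_q$ is cohomologous to $K\kappa$ on $F_w$.

Let $a\in\mathbb R$ and $t>0$, and put $v=\min\{(\varphi-a)_+,t\}$. Integration by parts gives
\begin{align*}
\int_{\{a<\varphi<a+t\}}d\varphi\wedge d^c\varphi\wedge\kappa_q^{n-2}
&=-\int_{F_w}v\,\ddc\varphi\wedge\kappa_q^{n-2}\\
&\leq\int_{F_w}v\,\kappa\wedge\kappa_q^{n-2}\leq K^{n-2}Vt .
\end{align*}
Thus $\int_{B_q}|\nabla v|^2\leq Ct$ in the Euclidean metric. Take for $a$ a median $a_q$ of $\varphi$ on $B_q$. Then $v$ vanishes on half of $B_q$, and the Sobolev--Poincar\'e inequality gives $\|v\|_{L^{2n/(n-1)}(B_q)}\leq C\sqrt t$. Therefore
\[
|\{\varphi>a_q+t\}\cap B_q|\leq Ct^{-\frac n{n-1}} .
\]
The same argument, on the interval $(a_q-t,a_q)$, bounds the measure of $\{\varphi<a_q-t\}\cap B_q$. So
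\begin{equation}\label{eq:L1}
\int_{B_q}|\varphi-a_q|\leq C .
\end{equation}
Let $B'_q$ be the concentric ball of half the radius. Add the local potential of $\kappa$ to $\varphi$. The sub-mean value inequality and the local Skoda estimate for an $L^1$--bounded family of plurisubharmonic functions (cf. \cite[Theorem 4.4.5]{Hor}) give
\begin{equation}\label{eq:local}
\sup_{B'_q}\varphi\leq a_q+C,\qquad \int_{B'_q}e^{-\alpha(\varphi-a_q)}\leq C .
\end{equation}

Next we compare the medians. If $q$ and $q'$ are at small $\varpi$--distance in $F_w$, then $B_q\cap B_{q'}$ has measure bounded below. So $|a_q-a_{q'}|\leq C$ by \eqref{eq:L1}. By \eqref{eq:chart}, $F_w\cap Q$ has a bounded number of connected components. Each one is the image of a convex set, on which the real parts of the $\log z_l$ range over a simplex of size $O(\tau)$. The imaginary parts can be reduced modulo a fixed lattice. So each component has intrinsic $\varpi$--diameter at most $C\tau$. Since $F_w$ is connected, its $\varpi$--diameter is at most $C\tau$ as well.

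It follows that $|a_q-a_{q'}|\leq C\tau$ for all $q,q'$. By \eqref{eq:local}, $\sup\varphi\leq a_q+C\tau$ for every $q$. Finally $F_w$ is covered by $O(\tau^{n-1})$ balls $B'_q$, and $\kappa\leq\varpi$. Summing \eqref{eq:local} proves \eqref{eq:skoda}.

For $w$ in a compact subset of $\CC\setminus\Sigma$, the same proof works with ordinary charts and $\kappa_q=\kappa$. The last statement follows from Jensen's inequality.
\end{proof}

\section{The existence of complete twisted metrics}\label{sec:4}

In this section we assume $\delta\geq0$. Let
\[
\chi=\frac1{nV}f_*\mu,\qquad \nu=\frac1{nV}f_*\kappa^n,\qquad \gamma=(1+|w|^2)\,\theta .
\]
The form $\chi$ may be singular at $\Sigma$. We fix a smooth positive form $\chi^\flat$ on $\CC$ which equals $\chi$ for large $|w|$. By Lemma \ref{lem:fibre}, there is $c_0>0$ such that
\begin{equation}\label{eq:c0}
\chi^\flat\geq2c_0\gamma .
\end{equation}

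\begin{prop}\label{prop:exist}
Every sequence $\eps\to0$ has a subsequence along which $\omega_\eps$ converges in $C^\infty_{loc}(U)$ to a K\"ahler metric $\omega=\kappa+\chi^\flat+\ddc\varphi$ with $\omega^n=\mu$. It satisfies
\begin{equation}\label{eq:limit}
|\varphi|\leq C\tau\ \text{ on }U,\qquad \tr_\omega\gamma_0\leq C\ \text{ on }\{|w|\geq1\}.
\end{equation}
In particular $\omega$ is complete.
\end{prop}

We first recall the facts about \eqref{eq:approx} that we use. The measure $\rho_\eps\mu$ is a smooth positive volume form on $M$ times $\prod|\sigma_i|^{2b_i}$, where
\[
b_i=e_i+bm_i-1+(1+\delta)m_i\geq m_i-1\geq0 .
\]
Its mass tends to $+\infty$ as $\eps\to0$, by Lemma \ref{lem:fibre}. Define $A_\eps$ by
\[
\int_M\kappa^n+nVA_\eps=\int_U\rho_\eps\mu .
\]
For small $\eps$, the form $\kappa+A_\eps\theta$ is K\"ahler and has the same mass as $\rho_\eps\mu$. For a right-hand side of this type, Yau's theorem (\cite{Yau}; see also \cite[Theorem B.1]{BBEGZ}) gives a solution
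\[
\omega_\eps=\kappa+A_\eps\theta+\ddc\tilde\varphi_\eps ,
\]
where $\tilde\varphi_\eps$ is bounded on $M$ and smooth on $U$, and $\omega_\eps\leq C_\eps\kappa$. Combining the last inequality with the equation, we get
\begin{equation}\label{eq:apriori}
\tr_{\omega_\eps}\kappa\leq C_\eps e^{N_0\tau},
\end{equation}
where $N_0$ does not depend on $\eps$.

We also need barriers. Put $T=\log\eps^{-2}$. Let $p_\eps\geq0$ be the radial function on $\CC$ with $\ddc p_\eps=c_0\rho_\eps\gamma$ and $p_\eps(0)=0$. The derivative $dp_\eps/ds$ is the mass of $c_0\rho_\eps\gamma$ on the disc $\{|w|^2\leq e^s\}$. The mass of $\gamma$ on this disc is $\log(1+e^s)$, and $\rho_\eps\geq2^{-1-\delta}$ for $s\leq T$. Hence
\begin{equation}\label{eq:p}
c_1\,s\min\{s,T\}\leq p_\eps\quad(s\geq0),\qquad p_\eps\leq C\tau^2,\qquad p_\eps\leq C_\eps\tau .
\end{equation}
Constants without the subscript $\eps$ are independent of $\eps$, which is always taken small.

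\begin{proof}[Proof of Proposition \ref{prop:exist}]
\textbf{Step 1: the energy estimate.}

For a finite signed measure $m$ on $\CC$, let $P[m](w)=\int\log|w-\zeta|^2\,dm(\zeta)$, so that $\ddc P[m]=m$. Suppose that the density of $m$ is locally bounded off $\Sigma$, and is $O(|w|^{-2-a})$ at infinity for some $a>0$. Then $P[m]-m(\CC)\tau$ is bounded outside any neighbourhood of $\Sigma$. The bound depends only on the neighbourhood, these bounds and the total variation.

Put $\chi_\eps=\rho_\eps\chi^\flat$ and $\varphi_\eps=\tilde\varphi_\eps+A_\eps\tau-P[\chi_\eps]$. Then
\[
\omega_\eps=\kappa+\chi_\eps+\ddc\varphi_\eps\quad\text{on }U .
\]
Let $m_\eps=\rho_\eps(\chi-\chi^\flat)-\nu$. By Lemma \ref{lem:fibre}, these measures satisfy the above hypotheses uniformly in $\eps$. The definition of $A_\eps$ gives $A_\eps-\int\chi_\eps=m_\eps(\CC)$. Therefore
\begin{equation}\label{eq:slope}
\varphi_\eps=m_\eps(\CC)\,\tau+O_\eps(1),\qquad |m_\eps(\CC)|\leq C .
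\end{equation}
Since $(\omega_\eps-\chi_\eps)^n=\omega_\eps^n-n\chi_\eps\wedge\omega_\eps^{n-1}$, Lemma \ref{lem:energy} gives
\[
\ddc E_\kappa(\varphi_\eps)=\rho_\eps\chi-\chi_\eps-\nu=m_\eps .
\]
So $E_\kappa(\varphi_\eps)-P[m_\eps]$ is a harmonic function on $\CC$ with at most logarithmic growth, and it is constant. We add a constant to $\varphi_\eps$ to make it zero. For every neighbourhood $W$ of $\Sigma$ we then have
\begin{equation}\label{eq:E}
|E_\kappa(\varphi_\eps)|\leq C_W\tau\quad\text{on }\CC\setminus W .
\end{equation}

We deduce that for every $N>0$ there is $K$, independent of $\eps$, such that
\begin{equation}\label{eq:tail}
\mu\big(\{|\tau-t|\leq1,\ \varphi_\eps<-Kt\}\big)<e^{-Nt}\qquad\text{for all }t\geq1 .
\end{equation}
Indeed, for $w\notin W$ we have $\sup_{F_w}\varphi_\eps\geq-C_W\tau$ by \eqref{eq:E}. By Proposition \ref{prop:skoda} and \eqref{eq:crude}, the part of the set in \eqref{eq:tail} which lies outside $f^{-1}(W)$ has measure at most $e^{(C-\alpha K)t}$. Here $C$ and $\alpha$ depend on $W$. Choose $t_1$ with $\Sigma\subset\{\tau<t_1-1\}$. Then choose $W\subset\{\tau<t_1-1\}$ so small that $\mu(f^{-1}(W))<\frac12e^{-Nt_1}$. Taking $K$ large proves \eqref{eq:tail}.

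\textbf{Step 2: $C^0$ estimate.}

We claim that
\begin{equation}\label{eq:C0}
|\varphi_\eps|\leq C\tau .
\end{equation}
For the lower bound we use B{\l}ocki's version of the ABP method \cite{Bl}. Let $p=p_{\eps_0}$, where $\eps_0$ will be fixed below, and let $\eps\leq\eps_0$. By \eqref{eq:c0}, $\ddc p\leq\chi_\eps$. By \eqref{eq:p} and \eqref{eq:slope}, if $\eps_0$ is small then $\varphi_\eps+p\to+\infty$ at $D$. So this function attains its minimum at some $q\in U$.

Use a fixed finite atlas of $M$, and translate the coordinates so that $z(q)=0$. Let $B$ be the ball $\{|z|<r\}$ with $r=c_2e^{-\tau(q)}$. For a small fixed $c_2$ we have $\overline B\subset U$ and $|\tau-\tau(q)|\leq1$ on $B$. Choose $c_3>0$ with $\kappa\geq c_3\ddc|z|^2$ in all the charts, and put
\[
G=\varphi_\eps+p+c_3|z|^2 .
\]
Then $\ddc G\leq\omega_\eps$, and $G\geq G(0)+c_3r^2$ on $\partial B$. Let $\Gamma\subset B$ be the set of points where $|DG|<c_3r$ and the tangent plane of $G$ lies below the graph of $G$ over $B$. For every $\xi\in\mathbb R^{2n}$ with $|\xi|<c_3r$, the function $G-\xi\cdot z$ has an interior minimum. Thus $DG(\Gamma)$ contains the ball of radius $c_3r$. On $\Gamma$ we have $G\leq G(0)+c_3r^2$ and $D^2G\geq0$. The second inequality implies
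\[
\det D^2G\leq4^n(\det G_{k\bar l})^2\leq C\Phi^2 ,
\]
where $\Phi$ is the density of $\mu$ in the chart; here we used $\omega_\eps^n\leq\mu$. Since $\Phi\leq e^{C\tau}$, the area formula gives
\[
r^{2n}\leq C\int_\Gamma\Phi^2\leq e^{C\tau(q)}\mu(\Gamma).
\]
Hence $\mu(\Gamma)\geq e^{-N\tau(q)}$, where $N$ does not depend on $\eps$ or $\eps_0$.

Let $K$ be given by \eqref{eq:tail} for this $N$. We now fix $\eps_0$ so small that also $p\geq K\tau-C$. By \eqref{eq:tail}, there is $q'\in\Gamma$ with $\varphi_\eps(q')\geq-K\tau(q)$. So
\[
\min_U(\varphi_\eps+p)=G(0)\geq G(q')-c_3r^2\geq p(q')-K(\tau(q')+1)-C\geq-C .
\]
Since $p\leq C\tau$, we get $\varphi_\eps\geq-C\tau$.

For the upper bound, fix $W$ and let $w\notin W$. Apply the lower bound to the terms with $k<n-1$ in the definition of $E_\kappa(\varphi_\eps)$. With \eqref{eq:E} this gives $\int_{F_w}\varphi_\eps\kappa^{n-1}\leq C_W\tau$. By Proposition \ref{prop:skoda}, $\sup_{F_w}\varphi_\eps\leq C_W\tau$.

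It remains to consider a point $x$ of a singular fibre. In a chart at $x$, choose a complex line through $x$ on which $f$ is not constant. A small circle around $x$ in this line avoids the singular fibres. Its translates by small vectors stay in a compact set which also avoids them, and on this set $\varphi_\eps\leq C$. Locally $\ddc\varphi_\eps\geq-C\kappa$. So the sub-mean value inequality bounds $\varphi_\eps$ from above near $x$. The singular fibres are compact, and \eqref{eq:C0} follows.

\textbf{Step 3: uniform Laplace estimate.}

Write $\Delta=\Delta_{\omega_\eps}$ and $\tr=\tr_{\omega_\eps}$. By \eqref{eq:p} and \eqref{eq:C0}, there is a constant $C_1$ such that $S_\eps=\varphi_\eps+p_\eps+C_1$ satisfies
\begin{equation}\label{eq:S}
\tfrac12p_\eps\leq S_\eps\leq C\tau^2
\end{equation}
for all small $\eps$. By \eqref{eq:c0},
\begin{equation}\label{eq:DS}
\Delta S_\eps=n-\tr\kappa-\rho_\eps\tr(\chi^\flat-c_0\gamma)\leq n-\tr\kappa-\tfrac12\rho_\eps\tr\chi^\flat .
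\end{equation}
Let $B_0\geq0$ be an upper bound for the bisectional curvature of $\kappa$. By \eqref{eq:ric} and the Chern--Lu inequality \cite{Lu}, we have $\Delta\log\tr\kappa\geq-B_0\tr\kappa$. So $H=\log\tr\kappa-(B_0+1)S_\eps$ satisfies
\[
\Delta H\geq\tr\kappa-n(B_0+1).
\]
Near $D$ we have $S_\eps\geq\frac12c_1Ts$. Since $T$ is large, \eqref{eq:apriori} shows that $H\to-\infty$ at $D$. At a maximum of $H$ we have $\tr\kappa\leq n(B_0+1)$ and $S_\eps\geq0$. Therefore
\begin{equation}\label{eq:C2}
\tr_{\omega_\eps}\kappa\leq Ce^{(B_0+1)S_\eps}\leq e^{C\tau^2}.
\end{equation}
Together with $\omega_\eps^n\leq\mu$, this makes $\omega_\eps$ uniformly equivalent to $\kappa$ on compact subsets of $U$. The local Evans--Krylov and Schauder estimates bound all derivatives of $\varphi_\eps$ there. Since $\rho_\eps\to1$ smoothly on compact sets, a subsequence converges to $\varphi$. The limit $\omega=\kappa+\chi^\flat+\ddc\varphi$ is K\"ahler, $\omega^n=\mu$, and $|\varphi|\leq C\tau$.

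\textbf{Step 4: completeness.}

On $\{|w|\geq1\}$ put $\xi_\eps=\tr\gamma_0$. The metric $\gamma_0$ is flat and $\Ric(\omega_\eps)\geq0$. So the Chern--Lu inequality gives $\Delta\log\xi_\eps\geq0$ where $\xi_\eps>0$. Consider
\[
H=\log\xi_\eps-\lambda S_\eps,\qquad \lambda=C_2/T .
\]
By \eqref{eq:p} and \eqref{eq:S}, $\lambda S_\eps\geq\frac12c_1C_2s$ for $s\geq T$. Also $\xi_\eps\leq C_\eps e^{(N_0+1)\tau}$ by \eqref{eq:apriori}. So we can fix $C_2$ such that $H\to-\infty$ at $D$ and
\[
-\log\rho_\eps\leq C+(1+\delta)(s-T)_+\leq C+\lambda S_\eps .
\]
If $H$ attains its maximum on $\{|w|=1\}$, then $H\leq C$ by \eqref{eq:C2}. At an interior maximum we have $\Delta S_\eps\geq0$, and \eqref{eq:DS} gives $\rho_\eps\tr\chi^\flat\leq2n$. Since $\chi^\flat\geq c_0\gamma_0$ on $\{|w|\geq1\}$, it follows that $\rho_\eps\xi_\eps\leq C$ there. So $H\leq C$ in this case too.

Thus $\xi_\eps\leq Ce^{\lambda S_\eps}$. As $\eps\to0$ we have $\lambda\to0$, while $S_\eps$ stays locally bounded. Hence $\tr_\omega\gamma_0\leq C$. This says that the proper function $s$ has bounded gradient on $\{|w|\geq1\}$, so $\omega$ is complete.
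\end{proof}

Since $\chi^\flat$ is $\ddc$--exact on $\CC$, the existence statements in Theorems \ref{thm:1} and \ref{thm:2} are proved.

\section{Uniqueness result and the necessary condition}\label{sec:5}

We first complete the proof of Theorem \ref{thm:2}.

\begin{prop}\label{prop:unique}
Let $\omega_1$ be a metric given by Proposition \ref{prop:exist}. If $\omega_2=\omega_1+\ddc u$ is a complete K\"ahler metric on $U$ with $\omega_2^n=\mu$, then $\omega_2=\omega_1$.
\end{prop}

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\omega_2$ with respect to $\omega_1$. Their product is $1$, so $\lambda_n\geq1$ and
\begin{equation}\label{eq:e}
\mathsf e:=\tr_{\omega_1}\omega_2-n=\sum_k(\lambda_k-1-\log\lambda_k)\geq\tfrac12(1-\lambda_n^{-1})^2 .
\end{equation}
Write $J=J_{\omega_1}(u)$. By Lemma \ref{lem:energy}, $\ddc J=\frac1{nV}f_*(\mathsf e\mu)\geq0$. For large $|w|$, define a measure $\mu_w$ on $F_w$ by $\mu=\mu_w\wedge\gamma_0$. Let $y(s)$ be the mean of $J$ on the circle $\{|w|^2=e^s\}$. For large $s$,
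\begin{equation}\label{eq:y}
y'(s)=\frac1{nV}\int_{\{|w|^2\leq e^s\}}\mathsf e\,\mu,\qquad
y''(s)=\frac1{nV}\operatorname*{mean}_{|w|^2=e^s}\int_{F_w}\mathsf e\,\mu_w .
\end{equation}
So $y$ is convex and nondecreasing. It suffices to show that $y(s_k)=o(s_k)$ along some sequence $s_k\to\infty$. Then $y'\equiv0$, so $\mathsf e\equiv0$ and $\omega_2=\omega_1$.

Put $\xi_l=\tr_{\omega_l}\gamma_0$ for $l=1,2$. Then
\begin{equation}\label{eq:fibvol}
\omega_l^{n-1}|_{F_w}=\tfrac1n\,\xi_l\,\mu_w .
\end{equation}
By \eqref{eq:limit}, $\xi_1\leq C$. The metric $\omega_2$ is complete with nonnegative Ricci curvature, and $s$ is a positive harmonic function on $\{|w|>1\}$. The set $\{|w|\geq2\}$ has positive distance from the compact set $\{|w|\leq1\}$. So the Cheng--Yau gradient estimate \cite{CY} gives $\xi_2\leq Cs^2$ on $\{|w|\geq2\}$. With \eqref{eq:crude} we obtain, for large $|w|$,
\begin{equation}\label{eq:dens}
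\omega_l^{n-1}\leq e^{C\tau}\kappa^{n-1}\quad\text{on }F_w .
\end{equation}

On $F_w$ write $\omega_l=\kappa+\ddc\varphi_l$ with $\sup\varphi_l=0$. Then $u-(\varphi_2-\varphi_1)$ is constant on $F_w$. Put $v=|\varphi_1|+|\varphi_2|$. By Proposition \ref{prop:skoda}, \eqref{eq:dens} and the Cauchy--Schwarz inequality, for a fixed large $K$,
\[
\int_{F_w}(v-K\tau)_+(\omega_1^{n-1}+\omega_2^{n-1})\leq e^{C\tau}\int_{F_w}e^{\frac\alpha2(v-K\tau)}\kappa^{n-1}\leq1 .
\]
Let $L(w)=\int_{F_w}|\omega_1^{n-1}-\omega_2^{n-1}|$. It follows that
\begin{equation}\label{eq:J}
VJ(w)\leq VI_{\omega_1}(u)(w)\leq K\tau L(w)+1 .
\end{equation}
Since $L\leq2V$, we get $y(s)\leq Cs$. By convexity $y'$ is bounded, so $y''$ is integrable at infinity. Choose $s_k\to\infty$ with $y''(s_k)\to0$.

Now $\omega_2\leq\lambda_n\omega_1$ gives $\xi_2\geq\xi_1/\lambda_n$. By \eqref{eq:e}, $(\xi_1-\xi_2)_+\leq\xi_1\sqrt{2\mathsf e}$. The two measures in \eqref{eq:fibvol} both have mass $V$. Therefore
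\begin{align*}
L(w)=\frac2n\int_{F_w}(\xi_1-\xi_2)_+\,\mu_w
&\leq C\Big(\int_{F_w}\xi_1\,\mu_w\Big)^{\frac12}\Big(\int_{F_w}\xi_1\mathsf e\,\mu_w\Big)^{\frac12}\\
&\leq C\Big(\int_{F_w}\mathsf e\,\mu_w\Big)^{\frac12},
\end{align*}
where we used $\xi_1\leq C$. Averaging \eqref{eq:J} over the circle and using \eqref{eq:y}, we get
\[
y(s_k)\leq Cs_k\sqrt{y''(s_k)}+C=o(s_k).\qedhere
\]
\end{proof}

Next we complete the proof of Theorem \ref{thm:1}. We use Osserman's lemma \cite[Lemma 9.6]{Oss}: if $g$ is holomorphic without zeros on $\{|w|>r_0\}$, and $\int|g|\,|dw|=\infty$ along every path tending to infinity, then $g$ has at most a pole at infinity.

\begin{prop}\label{prop:nec}
If $\omega$ is a complete K\"ahler metric on $U$ which solves \eqref{eq:main}, then $\omega^n/\mu$ is constant and $\delta\geq0$.
\end{prop}

\begin{proof}
The function $\log(\omega^n/\mu)$ is pluriharmonic, so it is constant on each fibre. It descends to a continuous function on $\CC$ which is harmonic off $\Sigma$, and hence harmonic. Thus $\omega^n=|g(w)|^2\mu$ for an entire function $g$ without zeros. By Lemma \ref{lem:fibre},
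\[
\chi_\omega\approx|g|^2e^{\delta s}s^j\gamma_0\quad\text{for large }|w| .
\]
Closed $\omega$--balls are compact, so $\bar d(w)\to\infty$ as $w\to\infty$. By Lemma \ref{lem:dist}, every path tending to infinity has infinite $\chi_\omega$--length. Its length for $|w^Ng|\,|dw|$ is then also infinite, if $N$ is a fixed large integer. By Osserman's lemma $g$ is a polynomial, so it is constant. Finally, a radial ray has infinite length for $e^{\delta s}s^j\gamma_0$ only if $\delta\geq0$.
\end{proof}

\section{The limit behavior and some examples}\label{sec:6}

By Propositions \ref{prop:exist} and \ref{prop:unique}, all subsequential limits of $\omega_\eps$ coincide. This proves the first part of Theorem \ref{thm:3}. For the second part, we sharpen the last estimate in \eqref{eq:limit}.

\begin{lem}\label{lem:schwarz}
The function $q=\tr_\omega\chi$ is bounded for large $|w|$.
\end{lem}

\begin{proof}
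Write $\Delta=\Delta_\omega$ and $\xi=\tr_\omega\gamma_0$, and work on $\{s\geq s_0\}$ with $s_0$ large. Put $q_0=e^{\delta s}s^j\xi$. Then $q_0\approx q$ and $\xi\leq Cq$. Also $\log q_0\leq Cs$ by \eqref{eq:limit}.

Let $S$ be the limit of $S_\eps$. By \eqref{eq:p}, \eqref{eq:S} and \eqref{eq:DS}, we have $S\geq\frac12c_1s^2$ and $\Delta S\leq n-\frac12q$. Choose $C_3$ with $|\varphi|\leq C_3s$, and put $S'=\varphi+2C_3s$. Then $C_3s\leq S'\leq3C_3s$ and $\Delta S'\leq n-q$. For $\lambda>0$, the function
\[
H=\log q_0+\log s-\log S'-\lambda S
\]
tends to $-\infty$ at $D$. We have $\Delta\log\xi\geq0$, $\Delta s=0$ and $\Delta\log s=-\xi/s^2$. Therefore
\[
\Delta H\geq-\frac{(j+1)\xi}{s^2}+\frac{q-n}{S'}+\lambda\Big(\frac q2-n\Big).
\]
Where $q>2n$, the right-hand side is at least $\frac q{6C_3s}-\frac{Cq}{s^2}$, which is positive if $s_0$ is large. So $q\leq2n$ at an interior maximum of $H$. Hence $H\leq C$ with $C$ independent of $\lambda$. Now let $\lambda\to0$.
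\end{proof}

\begin{proof}[Proof of the volume estimate in Theorem \ref{thm:3}]
Put $\varrho(s)=\int_{s_0}^se^{\delta t/2}t^{j/2}\,dt$, and let $a(r)$ be the $\chi$--area of $\{s\geq s_0,\ \varrho\leq r\}$. If $\delta=0$, then $\varrho\approx s^{(j+2)/2}$, and the area up to level $s$ is comparable to $s^{j+1}$. If $\delta>0$, then $\varrho^2$ and this area are both comparable to $e^{\delta s}s^j$. So for large $r$, $a(r)$ has the growth stated in the theorem.

By Lemma \ref{lem:schwarz}, $\varrho$ has bounded $\omega$--gradient. Hence
\[
\mu(B_\omega(o,r))\leq C+nV\,a(Cr).
\]
Conversely, apply Lemma \ref{lem:dist} along radial rays. If $s\geq s_0$ and $\varrho\leq r$, with $r\geq1$, then $\bar d(w)\leq Cr$. By Markov's inequality, $B_\omega(o,2Cr)\cap F_w$ has $\omega^{n-1}$--measure at least $V/2$. Since $n\,\omega^{n-1}\wedge\chi=q\mu\leq C\mu$, we get $\mu(B_\omega(o,2Cr))\geq a(r)/C$.
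\end{proof}

We end with some applications, all with $\eta=0$.

\begin{rem}
Consider a tame compactified Landau--Ginzburg model in the sense of Katzarkov--Kontsevich--Pantev \cite{KKP}, whose potential is proper with connected fibres. Its boundary is the fibre at infinity, and its volume form has simple poles there. So $R(f)=0$, and the model carries complete Ricci-flat K\"ahler metrics with volume growth $r^{(2j+2)/(j+2)}$. In dimension two these are the metrics of \cite{Hein} which are used in the SYZ mirror symmetry of \cite{CJL}.
\end{rem}

\begin{cor}
Let $Y$ be a Fano manifold of dimension $n\geq2$ with $-K_Y$ globally generated. Let $P$ be any nonzero anticanonical section, and let $P'$ be a general one. Then
\[
U=\{P'+wP=0\}\subset Y\times\CC
\]
admits a complete Ricci-flat K\"ahler metric. It contains $Y\setminus\{P=0\}$ as a Zariski open subset.
\end{cor}

\begin{proof}
The linear system spanned by $wP$ and $H^0(Y,-K_Y)$ has no base points on $Y\times\CC$. So $U$ is smooth by Bertini's theorem, and $K_U$ is trivial by adjunction. The fibres are ample divisors in $Y$, so they are connected. Let $M$ be a resolution of the closure of $U$ in $Y\times\PP^1$ which is an isomorphism over $U$. It is birational to $Y$, so $H^0(M,K_M)=0$. Now apply Corollary \ref{cor:1}.
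\end{proof}

For example, take $Y=\PP^n$ and $P=X_0X_1\cdots X_n$. Then $R(f)=0$ and $j=n-1$, so the degeneration at infinity is maximal and the volume growth is $r^{2n/(n+1)}$. On the other hand, let $M\subset\PP^n\times\PP^1$ be a smooth hypersurface of bidegree $(n+1,k)$ with $k\geq2$. The complement of a fibre has trivial canonical bundle, but $K_M=\mathcal O(0,k-2)|_M$ has a section. So this complement admits no complete Ricci-flat K\"ahler metric.

\end{document}
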